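\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Prym}{\operatorname{Prym}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title[The Collapse of Hitchin's Metric]
{The Collapse of Hitchin's Metric under Nodal Degeneration of the Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper determines the large scale limit of Hitchin's hyperk\"ahler
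metric, in every rank, when the underlying curve degenerates to an
arbitrary singular stable curve.

Fix coprime integers $n\geq 2$ and $d$. For a smooth projective complex
curve of genus $g\geq2$, the solutions of Hitchin's equations of rank $n$,
degree $d$ and fixed determinant form a complete hyperk\"ahler manifold of
real dimension $4m$, where $m=(n^2-1)(g-1)$ (cf. \cite{H1}, \cite{Ni},
\cite{Si}). The underlying manifold depends only on $n,d,g$, but the metric
depends on the curve. Swoboda proved a gluing theorem for rank two
solutions near a nodal curve, and proposed the problem of describing the
behaviour of the metric under such a degeneration (cf. the end of the
introduction of \cite{Sw1}, and \cite{Sw2} for the Hitchin fibration).
Since the metrics are Ricci-flat, they have pointed Gromov--Hausdorff
limits along subsequences. The difficulty is to identify these limits.

Two neighbouring questions are better understood.

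The first concerns compact manifolds. Odaka showed that degenerating
abelian varieties, rescaled to diameter one, converge to real tori
\cite{Od}. Collapsing hyperk\"ahler manifolds with a Lagrangian fibration
were treated by Gross and Wilson \cite{GW} and by Tosatti and Zhang
\cite{TZ}. There the limit is the base of the fibration with its special
K\"ahler metric, in agreement with the picture of \cite{KS}.

The second concerns a fixed curve. Along generic rays, Hitchin's metric is
asymptotic to the semiflat metric (cf. \cite{MSWW}, \cite{DN}, \cite{Fr}).
Limits in which parabolic weights degenerate are studied in \cite{HHM} and
\cite{FY}.

In our situation the fibres of the Hitchin map collapse only in part. To
state the result, let $\Cc\to\Delta$ be a family of stable curves $C_t$
over a disc, with $C_t$ smooth for $t\neq0$ and $C_0$ singular. Let $E$ be
the set of nodes of $C_0$, and let $zz'=t^{w_e}$ be the local equation of
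$\Cc$ at $e\in E$. Let $\tilde C_0$ be the normalization and
$D\subset\tilde C_0$ the preimage of $E$. We write $(M_t,h_t)$ for the
moduli space of $C_t$ with Hitchin's metric and put
$$
\ell:=-\frac1{2\pi}\log|t|.
$$
The limit has two kinds of factors. The first is the base
$$
B':=\bigoplus_{k=2}^nH^0\bigl(\tilde C_0,K^k((k-1)D)\bigr)
$$
of the strongly parabolic Hitchin system of $(\tilde C_0,D)$. A dense
Zariski open subset $B'_\reg$ carries the special K\"ahler metric $G'$
(cf. \ref{sK}). The second is the flat orbifold
$$
Y:=(T\times\mathfrak t_\C)/S_n,\qquad
h_Y:=\sum_{i=1}^n\bigl(d\alpha_i^2+|d\beta_i|^2\bigr),
$$
where $T\subset(\R/2\pi\Z)^n$ and $\mathfrak t_\C\subset\C^n$ consist of
the tuples $\alpha$, resp. $\beta$, with sum zero.

\begin{theorem}\label{main}
\begin{enumerate}
\item The metric completion of $(B'_\reg,G')$ is homeomorphic to $B'$.
\item Let $t$ run through a sequence tending to zero, and let $o_t\in M_t$
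have nilpotent Higgs field. After passing to a subsequence,
$(M_t,h_t/\ell,o_t)$ converges in the pointed Gromov--Hausdorff sense to
the metric product
$$
Z:=B'\times\prod_{e\in E}(Y,\,w_eh_Y),
$$
pointed at a point with $b'=0$ and all $\beta_e=0$. The normalized volume
measures converge to a multiple of the Riemannian volume of $Z$.
\item The rescaled Hitchin maps (cf. section \ref{notation}) converge to
the map which sends $(b',(\alpha_e,\beta_e)_e)$ to $b'$ together with the
characteristic polynomials of the $\beta_e$.
\end{enumerate}
\end{theorem}

The subsequence is needed only because the base point may wander in a
compact part of $Z$. The limit has dimension $2m+(n-1)|E|$, so that each
node keeps $n-1$ directions of the Hitchin fibre from collapsing. If $n=2$
and $C_0$ has $3g-3$ nodes, then $B'=0$ and $Z$ is a flat orbifold of
dimension $9g-9$, a product of copies of $(S^1\times\C)/\pm1$. We obtain no
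rate of convergence.

The proof constructs no approximate solutions. It compares two facts about
the gradient of a Hitchin Hamiltonian. Its mean square over a fibre can be
computed exactly, for cohomological reasons. Its pointwise length has an
upper bound, because the Higgs field is almost normal on most of the curve.
In the limit the bound equals the mean, and so it is almost attained at
most points.

Section \ref{necks} contains estimates for solutions on long necks. In
section \ref{spectral} we study the degenerating spectral curves. The
comparison just described is made in section \ref{fibres}. In section
\ref{regular} we identify the limit over a Zariski open part of the Hitchin
base, and in the last section we show that the rest is added by metric
completion. Sections \ref{regular} and \ref{end} adapt ideas of Cheeger and
Colding on harmonic almost splitting maps and on geodesics avoiding small
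sets (cf. \cite{CC1}, \cite{CC2}). The passage from a H\"older potential to
a H\"older distance is an argument of Y.~Li \cite{Li}.

\section{Notation}\label{notation}

The following conventions are in force throughout.

\begin{itemize}
\item
We scale the coordinates $z,z'$ at the node $e$ by constants so that they
are defined for $|z|,|z'|<2$. The {\em neck}
$R_e:=\{|z|,|z'|\leq1\}\subset C_t$ is identified by
$z=\exp(-2\pi(s+i\theta))$ with $[0,\ell_e]\times\R/\Z$, where
$\ell_e=w_e\ell+O(1)$. The complement of the necks is the {\em thick part}.
We put $\delta:=\min(s,\ell_e-s)$ on $R_e$ and $\delta:=0$ on the thick
part. We give $C_t$ a conformal metric which is $ds^2+d\theta^2$ on the
necks and converges smoothly on compact subsets of $C_0\setminus E$.

\item
We fix a Hermitian bundle of rank $n$ and degree $d$ and a connection on
its determinant, trivialized outside a disc in the thick part. A
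{\em solution} is a pair $(A,\Phi)$ of a unitary connection with this
determinant and a trace-free endomorphism valued $(1,0)$-form, such that
$$
\nabla_\vartheta:=A+\psi_\vartheta,\qquad
\psi_\vartheta:=\tfrac12(e^{i\vartheta}\Phi+e^{-i\vartheta}\Phi^*),
$$
is projectively flat for all $\vartheta\in\R$. We write
$\Phi=\varphi\,(e^1+ie^2)$ in an oriented orthonormal coframe, and put
$|\varphi|^2:=\tr\varphi\varphi^*$ and $\|\Phi\|^2:=\int|\varphi|^2$.

\item
The metric $h_t$ is the quotient of $\int|\dot A|^2+|\dot\psi_0|^2$ by the
gauge group. Let $I$ be the complex structure of Higgs bundles. The
holonomy of $\nabla_\vartheta$ is holomorphic for a parallel complex
structure $J_\vartheta$ which anticommutes with $I$.
{\em All distances, balls and gradients on $M_t$ refer to $h_t/\ell$.}

\item
The Hitchin map sends a solution to the coefficients
$a_k\in H^0(C_t,\omega^k)$ of the characteristic polynomial of $\Phi$,
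where $\omega$ is the dualizing sheaf and $2\leq k\leq n$. It is proper and
surjective with connected fibres. On $R_e$ we regard $a_k$ as a function
and denote its constant Fourier coefficient by $r_{e,k}$. This defines a
holomorphic family of linear maps
$$
r:\bigoplus_kH^0(C_t,\omega^k)\to B'':=(\C^{n-1})^E .
$$
For $t=0$ the kernel is $B'$, and $r$ is onto since
$H^1(\tilde C_0,K^k((k-1)D))=0$. We choose a holomorphic trivialization of
the kernel and a splitting, both compatible with the grading. Then $(a_k)$
has coordinates $(c',r)\in B:=B'\times B''$. Let $\kappa\in\C^*$ act by
$\kappa^k$ in degree $k$. The {\em rescaled Hitchin map} is
$$
b=(b',r):M_t\to B,\qquad b':=\ell^{-1/2}\cdot c' .
$$
We regard $r_e$ as a monic polynomial of degree $n$, with roots
$\beta_{e,i}$.

\item
The parameter $t$ runs through a sequence tending to zero. Constants
$C,c>0$ do not depend on $t$.

\item
We use three facts about complete manifolds of fixed dimension with
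nonnegative Ricci curvature.

(BG) The Bishop--Gromov inequality: the quotient of $\vol B(x,R)$ by
$R^{\dim}$ is nonincreasing in $R$.

(CY) The estimate $|\nabla f|(x)\leq CR^{-1}\sup_{B(x,R)}|f|$ for harmonic
functions $f$ (cf. \cite{CY}).

(CC) The segment inequality (\cite{CC1}, Theorem 2.11): for measurable
$f\geq0$, the mean over $(x,y)\in B(p,R)^2$ of the integral of $f$ along a
minimal geodesic from $x$ to $y$ is at most $CR$ times the mean of $f$ over
$B(p,2R)$.
\end{itemize}

\section{Solutions on long necks}\label{necks}

\begin{lemma}\label{bounds}
\begin{enumerate}
\item If $b$ stays in a bounded set, then
$a_k=r_{e,k}+O(\ell^{k/2}e^{-2\pi\delta})$ on $R_e$, and on all of $C_t$
we have
$$
|\varphi|\leq C\bigl(1+\sqrt\ell\,e^{-2\pi\delta/n}\bigr).
$$
\item If $b(p_t)$ is bounded, then for each $R$ the maps $b$ are uniformly
bounded and uniformly Lipschitz on $B(p_t,R)$.
\end{enumerate}
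\end{lemma}

\begin{proof}
A holomorphic function near a node of $\Cc$ has the form
$f_0(t)+zf_1(z,t)+z'f_2(z',t)$. This gives the formula for $a_k$. It
follows that the eigenvalues of $\varphi$ satisfy the asserted bound. By
Simpson's estimate in its local form (\cite{Mo}, Proposition 2.1), the
norm $|\varphi|$ at the centre of a disc of fixed radius is at most
$C(1+L)$, if $L$ bounds the eigenvalues on the disc. This proves (1).

By (1) the function $\|\Phi\|/\sqrt\ell$ is bounded at $p_t$. It is
$1$-Lipschitz, so it is bounded on $B(p_t,R)$. Now
$|a_k|^{2/k}\leq C|\varphi|^2$, and $|a_k|^{2/k}$ is subharmonic in a local
coordinate. We apply the mean value inequality on a piece of $R_e$ of
length two where $\int|\varphi|^2\leq C$, and find that $r_e$ is bounded.
On the thick part the same inequality gives $|a_k|\leq C\ell^{k/2}$, so
$b'$ is bounded. Since $b$ is holomorphic, (CY) gives the Lipschitz bound.
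\end{proof}

\begin{lemma}\label{model}
Let $x_t\in M_t$ be such that $b(x_t)$ converges to $(b',r)$.
\begin{enumerate}
\item $\ell^{-1}[\varphi,\varphi^*]\to0$ in $L^2$ on compact subsets of
$C_0\setminus E$.
\item Let $0<\tau<1$, and translate $R_e$ so that $s=\tau\ell_e$ becomes
$s=0$. Then in suitable gauges a subsequence of the solutions converges
smoothly on compact sets to
$$
A=d+i\alpha\,d\theta,\qquad\varphi=\beta,
$$
where $\alpha$ and $\beta$ are constant diagonal matrices, $\alpha$ is
real, and $\beta$ has characteristic polynomial $r_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $k_t$ the Gauss curvature of $C_t$, the Bochner formula reads
$$
\Delta|\varphi|^2=2|\nabla_A\psi_0|^2+|[\varphi,\varphi^*]|^2
+2k_t|\varphi|^2 .
$$
Integrating against a cutoff function and using \ref{bounds}, we get
$\int|[\varphi,\varphi^*]|^2\leq C\ell$ on a compact subset of
$C_0\setminus E$. This proves (1).

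In (2) the field $\varphi$, and hence the curvature of $A$, is uniformly
bounded. By Uhlenbeck compactness and elliptic regularity a subsequence
converges to a solution on $\R\times\R/\Z$ with bounded $\varphi$. A
bounded subharmonic function on this cylinder is constant. By the Bochner
formula $\varphi$ is therefore parallel and normal, and so $A$ is flat. It
remains to diagonalize $\varphi$ and the holonomy of $A$ simultaneously.
\end{proof}

\section{Spectral curves}\label{spectral}

For $(c',r)\in B$ and $t\in\Delta$ let $S=S(t,c',r)$ be the spectral curve
in the total space of $\omega_{C_t}$. Let $\pi:S\to C_t$ be the projection
and $\lambda$ the tautological form on $S$. For a variation of $(c',r)$ we
denote by $\dot\lambda$ the derivative of $\lambda$ at a fixed point of
$C_t$.

Suppose that $t\neq0$ and that $S$ is smooth. Then the fibre of the Hitchin
map consists of the direct images of the line bundles on $S$ with a fixed
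norm. It is a torsor under the torus
$$
\Prym(S):=\ker\bigl(H^1(S,\R/2\pi\Z)\to H^1(C_t,\R/2\pi\Z)\bigr).
$$
The forms $\dot\lambda$ are exactly the holomorphic forms on $S$ with trace
zero (cf. \cite{H2}, \cite{BNR}). The class $[\lambda]\in H^1(S,\C)$ varies
holomorphically, with derivative $[\dot\lambda]$. Hence the Levi form of
$\|\lambda\|^2:=\frac i2\int\lambda\wedge\bar\lambda$ is
$\|\dot\lambda\|^2$.

\begin{definition}\label{sK}
For $b'\in B'$ let $\lambda_1,\dots,\lambda_n$ be the roots of the
corresponding polynomial, as multivalued forms on $\tilde C_0$. We put
$$
K'(b'):=\frac i2\int_{\tilde C_0}\sum_j\lambda_j\wedge\bar\lambda_j,
\qquad
G'(\dot b'):=\frac i2\int_{\tilde C_0}
\sum_j\dot\lambda_j\wedge\overline{\dot\lambda_j}.
$$
The sheaf $K^n((n-1)D)$ has a nonzero section on every component of
$\tilde C_0$, except on three-pointed lines when $n=2$. These contribute
nothing to $B'$, and we omit them here. Let $B'_\reg\subseteq B'$ be a
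dense Zariski open set over which the spectral curves are reduced and their
normalizations form a smooth family with constant ramification type.
\end{definition}

On these normalizations $\lambda$ is square integrable, hence holomorphic.
The form $\dot\lambda$ is holomorphic as well. Indeed, the derivative of a
local primitive of $\lambda$ is bounded, because the points of $D$ do not
move and the eigenvalues are bounded near the other branch points. As above
it follows that on $B'_\reg$ the form $G'$ is the Levi form of $K'$. It is
clearly positive definite.

\begin{construction}\label{U}
Call $S(t,c',r)$ {\em good} if it is smooth over the smooth points of $C_t$
and \'etale over the nodes. Let $\Pi=0$ be its local equation, and let
$\partial$ be the relative vector field dual to a generator of $\omega$.
Near a node we may take $\partial=z\partial_z-z'\partial_{z'}$. Then $S$
fails to be good if and only if $\Pi$, $\partial_\lambda\Pi$ and
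$\partial\Pi$ have a common zero. By properness this defines a closed
analytic subset of $\Delta\times B$, which is $\C^*$-invariant. It does not
contain $\{0\}\times B$: since $\omega^n$ is globally generated, the curve
$\lambda^n+a_n=0$ is good for general $a_n$. After shrinking $\Delta$ we
can thus find a polynomial $f(t,c',r)$ in $(c',r)$, with holomorphic
coefficients and $f(0,\cdot)\not\equiv0$, such that $S$ is good wherever
$f\neq0$.

Let $P(b',r)$ be the product of
\begin{enumerate}
\item the leading coefficient of $f(0,\kappa\cdot b',r)$ as a polynomial in
$\kappa$,
\item the discriminants of the $r_e$,
\item a nonzero polynomial in $b'$ which vanishes outside $B'_\reg$.
\end{enumerate}
We put $U:=\{P\neq0\}\subset B$. Observe that $|t|\ell^k\to0$ for every
$k$. Therefore for each compact subset of $U$ there is a $\kappa_0>0$ such
that, for $(b',r)$ in this subset,
$$
S(t,\kappa\cdot b',r)\ \text{ is good for }\
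\kappa_0/2\leq|\kappa|\leq\ell,
\eqno(*)
$$
provided $t$ is small or zero. Taking $\kappa=\sqrt\ell$, we see that the
fibres of $b:M_t\to B$ over this compact set are smooth tori.
\end{construction}

The {\em Hodge norm} of a class in $H^1(S,\C)$ is the $L^2$-norm of its
harmonic representative. We shall use the following consequence of the
Schwarz lemma for the period map. In a family of smooth compact curves of
given genus over a disc, the Hodge norms of a flat class at two points of
hyperbolic distance $\rho$ differ by a factor at most $e^{C\rho}$.

\begin{proposition}\label{base}
In the coordinates $b=(b',r)$ the metrics
$G_t:=\ell^{-1}\|\dot\lambda\|^2$ converge smoothly on compact subsets of
$U$ to
$$
G_0:=G'+\sum_{e,i}w_e|d\beta_{e,i}|^2 .
$$
\end{proposition}

\begin{proof}
The metric $G_t$ is the Levi form of $K_t:=\ell^{-1}\|\lambda\|^2$. We
split the integral defining $K_t$ into three parts and use \ref{bounds}.
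The part with $\delta\leq L$ tends to the corresponding part of $K'(b')$.
The part with $L\leq\delta\leq n\log\ell$ is at most
$Ce^{-4\pi L/n}+o(1)$. The rest tends to $\sum w_e|\beta_{e,i}|^2$. Thus
$K_t\to K'+\sum w_e|\beta_{e,i}|^2$ locally uniformly.

Over a small ball in $U$, the Hodge norms at different points are
equivalent, uniformly in $t$. Hence the holomorphic map
$b\mapsto[\lambda]/\sqrt\ell$ is bounded in the Hodge norm of the centre.
By Cauchy's estimates so are its derivatives, on a smaller ball. Since
$K_t$ is obtained from this map by the cup product, it is bounded in every
$C^k$-norm. So the convergence is smooth.
\end{proof}

For $b$ in a compact subset of $U$ and small $t$, the preimage in $S$ of
the middle circle of $R_e$ consists of $n$ circles $\gamma_{e,i}$, labelled
by the roots $\beta_{e,i}$. Evaluation on these circles is a homomorphism
$$
\chi:\Prym(S)\to T^E .
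$$
Let $\bar h$ be the flat metric on $\Prym(S)$ given by $\ell^{-1}$ times
the square of the Hodge norm.

\begin{lemma}\label{kernel}
The $\bar h$-diameter of $\ker\chi$ tends to zero, uniformly on compact
subsets of $U$.
\end{lemma}

\begin{proof}
It suffices to consider a convergent sequence of points $(b',r)$. We first
treat the curves $S(t,\kappa_0\cdot b',r)$. By $(*)$ they converge to a
good spectral curve $S_0$ over $C_0$, which arises by pinching the
$\gamma_{e,i}$. For these curves
$$
\ker\chi=\ker\bigl(H^1(S_0,\R/2\pi\Z)\to H^1(C_0,\R/2\pi\Z)\bigr).
$$

We claim that this group is connected. Let $C_v$ be a component of
$\tilde C_0$ and $S_v$ the pull-back of $S_0$ to $C_v$. The good curves
over $C_0$ form a connected family, which contains cyclic covers that are
totally ramified at some point of each $C_v$. So $S_v$ is connected and
$H_1(S_v,\Z)\to H_1(C_v,\Z)$ is onto. The second fact says that the norm
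map between the Jacobians has connected kernel. The first says that the
dual graphs of $S_0$ and $C_0$ have the same vertices, with $n$ edges over
each edge. On the cohomology of these graphs the norm map adds up the $n$
values over an edge, and so it is onto. It is also onto on coboundaries,
since $\R/2\pi\Z$ is divisible. Its kernel is therefore a quotient of
$T^E$. The claim now follows from the snake lemma.

Each class in $H^1(S_0,\R)$ is represented by a closed form which vanishes
near the nodes. Such a form can be transplanted to the nearby smooth curves
with bounded $L^2$-norm. Hence at $\kappa=\kappa_0$ the torus $\ker\chi$
has bounded diameter in the Hodge norm.

Now let $\kappa$ move from $\kappa_0$ to $\sqrt\ell$. In the annulus
$\kappa_0/2<|\kappa|<\ell$ this segment has hyperbolic length
$O(\log\log\ell)$. By $(*)$ the curves over the annulus are smooth, so the
Hodge norms change by a factor at most $(\log\ell)^C$. The circles
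$\gamma_{e,i}$ move continuously along the segment. The $\bar h$-diameter
is thus $O((\log\ell)^C/\sqrt\ell)$.
\end{proof}

\section{The metric along the Hitchin fibres}\label{fibres}

In this section all statements are uniform over compact subsets of $U$.
Functions on $B$ are also regarded as functions on $M_t$. A bar over a
function denotes its mean over a fibre of $b$, for the Haar measure. We use
real linear coordinates $b^j$ on $B$. They are harmonic on $M_t$.

\begin{lemma}\label{mean}
Let $u$ be a smooth real function on $U$.
\begin{enumerate}
\item The field $J_\vartheta\nabla u$ is tangent to the fibres and
translation invariant on them. All invariant fields on a fibre arise in
this way, and
$$
\overline{|\nabla u|^2}=|J_\vartheta\nabla u|^2_{\bar h}=|du|^2_{G_t}.
$$
\item Up to a constant factor, the volume of $M_t$ is the product of the
volume of $G_t$ and the Haar probability measures of the fibres.
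\end{enumerate}
\end{lemma}

\begin{proof}
We compare $M_t$ with the flat hyperk\"ahler space of rank one solutions on
$S$. In every rank, the holomorphic symplectic form for $I$ is the same
multiple of the antisymmetrization of
$\int\tr(\dot A^{0,1}\wedge\dot\Phi)$. Represent a tangent vector to
$\Prym(S)$ by a $(0,1)$-form $\xi$ which vanishes over a neighbourhood of
the branch points. It fixes $\Phi$ and changes $\bar\partial_A$ by
$\sum\xi_i\Pi_i$, where the $\Pi_i$ are the eigenprojectors of $\Phi$.
Since $\tr(\Pi_i\dot\Phi)=\dot\lambda_i$, its pairing with an arbitrary
tangent vector is $\int_S\xi\wedge\dot\lambda$, exactly as in the flat
model. So the Hamiltonian field $J_\vartheta\nabla u$ is the same invariant
field as in the flat model, where its length is $|du|_{G_t}$. All invariant
fields occur, by counting dimensions.

The class of the K\"ahler form $\omega_I$ is a multiple, again the same in
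every rank, of the integral over the curve of $ch_2-c_1^2/2n$ of a
universal bundle (cf. \cite{AB}, \cite{H1}). In the flat model one takes
$ch_2$ of a Poincar\'e bundle $\mathcal L$, normalized at a point of $S$.
On a Hitchin fibre the universal bundle is $\pi_*\mathcal L$, whose first
Chern class comes from $C_t$. By Grothendieck--Riemann--Roch we have
$\int_{C_t}ch_2(\pi_*\mathcal L)=\int_Sch_2(\mathcal L)$. So the
restriction of $\omega_I$ is cohomologous to the K\"ahler form of $\bar h$,
and its average under translations is equal to that form. For an invariant
field $V$ the field $IV$ is invariant too. Hence the mean of
$|V|^2=\omega_I(V,IV)$ is $|V|^2_{\bar h}$. This proves (1).

Hamiltonian flows preserve the volume, which therefore is
$q(b)\,db$ times the Haar measure for some density $q$. By (1) and the
harmonicity of the $b^j$ we have
$$
\textstyle\sum_k\partial_k(q\,G_t^{jk})=0.
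\eqno(**)
$$
These equations determine $q$ up to a constant. The Riemannian density of
$G_t$ satisfies them, since $G_t$ is K\"ahler.
\end{proof}

\begin{lemma}\label{pointwise}
We have $b^*G_0\leq(1+o(1))\,h_t/\ell$. Equivalently,
$|\nabla u|\leq(1+o(1))|du|_{G_0}$ at every point.
\end{lemma}

\begin{proof}
Consider points $x_t$ with $b(x_t)\to(b',r)\in U$, and tangent vectors
$(\dot A,\dot\Phi)$ at $x_t$ whose images in $B$ converge to $\dot b$. By
compactness it suffices to show that
$\liminf\ell^{-1}\|\dot\Phi\|^2\geq G_0(\dot b)$. We may pass to
subsequences.

If a bounded sequence of matrices $\varphi$ has separated eigenvalues and
$[\varphi,\varphi^*]\to0$, then the eigenprojectors are asymptotically
orthonormal. The variations $\dot\lambda_i=\tr(\Pi_i\dot\varphi)$ of the
eigenvalues then satisfy
$\sum|\dot\lambda_i|^2\leq(1+o(1))|\dot\varphi|^2$.

By \ref{model}(1) this applies, along a subsequence, to
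$\varphi/\sqrt\ell$ at almost every point of those components of
$\tilde C_0$ which contribute to $B'$. By Fatou's lemma, the part
$\{\delta\leq n\log\ell\}$ of the curve contributes at least $G'(\dot b')$
to the lower limit. By \ref{model}(2) it also applies to $\varphi$ at the
points $(\tau\ell_e,\theta)$ of $R_e$. There $\dot\lambda_i$ tends to
$\dot\beta_{e,i}$. Fatou's lemma in the variables $(\tau,\theta)$ shows
that the rest of $R_e$ contributes at least
$w_e\sum_i|\dot\beta_{e,i}|^2$.
\end{proof}

\begin{construction}\label{angles}
Let $Z^\circ\subset B'_\reg\times Y^E$ be the preimage of $U$, with the
Riemannian metric $h_Z:=G'+\sum w_eh_Y$. Let $W$ be a ball in $U$ which is
so small that, on a slightly larger ball, the roots $\beta_{e,i}$ can be
labelled and for some $\vartheta$ the pluriharmonic functions
$$
u_{e,i}:=-\operatorname{Im}(e^{i\vartheta}\beta_{e,i}),\qquad i=1,\dots,n,
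$$
take distinct values for each $e$. The part of $Z^\circ$ over $W$ is
$W\times T^E$.

By \ref{model}(2), the eigenvalues of the holonomy of $\nabla_\vartheta$
around $R_e$ have the form
$$
\exp(-\tilde u_{e,i}-\sqrt{-1}\,\alpha_{e,i}),\qquad
\tilde u_{e,i}=u_{e,i}+o(1).
$$
They are distinct, so they are $J_\vartheta$-holomorphic functions. We
obtain a map with harmonic components
$$
\mu_t:=(b,\alpha):b^{-1}(W)\to W\times T^E .
$$
By \ref{pointwise}, a ball of fixed radius around a point of $b^{-1}(W)$
lies over the larger ball. So we can apply (CY) to
$\tilde u_{e,i}-u_{e,i}$. The Cauchy--Riemann equations then give, for a
suitable sign of $J_\vartheta$,
$$
\nabla\alpha_{e,i}=J_\vartheta\nabla u_{e,i}+o(1).
\eqno(\dagger)
$$

Let $N$ be the eigenline bundle of $\pi^*\Phi$ on $S$, with the induced
Hermitian metric. By \ref{model}(2), the holonomy of its Chern connection
along $\gamma_{e,i}$ is $\exp(-\sqrt{-1}\,\alpha_{e,i})+o(1)$. In
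particular, up to $o(1)$ the map $\mu_t$ does not depend on $W$ and
$\vartheta$.
\end{construction}

\begin{proposition}\label{gram}
Let $\Gamma$ be the matrix of scalar products of the gradients of the
components of $\mu_t$. Then $\Gamma\leq(1+o(1))h_Z^{-1}$ at every point,
and the mean of $|\Gamma-h_Z^{-1}|$ over each fibre of $b$ is $o(1)$.
\end{proposition}

\begin{proof}
For the block belonging to the $b^j$, the inequality is \ref{pointwise}. By
\ref{mean} and \ref{base}, the difference of its two sides is a
semipositive matrix with mean $o(1)$. This gives the second assertion for
that block. By $(\dagger)$ the mixed block is $o(1)$, since
$J_\vartheta\nabla u_{e,i}$ is tangent to the fibres. Again by $(\dagger)$,
the block belonging to the $\alpha_{e,i}$ agrees up to $o(1)$ with the one
formed from the $u_{e,i}$. For $h_Z$ the forms $d\alpha_{e,i}$ have the
same scalar products as the forms $du_{e,i}$, and the proposition follows.
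\end{proof}

\begin{proposition}\label{fibre}
If $x,y$ lie in the same fibre $F$ over $W$, then
$$
\operatorname{dist}(x,y)\leq C\,|\alpha(x)-\alpha(y)|+o(1).
$$
In particular the fibres have bounded diameter. Moreover,
$F\cap B(x,\eps)$ has Haar measure at least $c(\eps)>0$.
\end{proposition}

\begin{proof}
By \ref{mean} and \ref{pointwise}, the metric induced on $F$ is at most
$(1+o(1))\bar h$. So it suffices to prove the inequality for $\bar h$. The
last assertion then follows from (BG) for the flat torus.

Choose an origin $x_0\in F$ and identify $F$ with $\Prym(S)$. The eigenline
bundle $N_x$ is the tensor product of $N_{x_0}$ with the flat bundle $x$.
Its metric differs from the product metric by a positive function on $S$,
which up to a constant depends continuously on $x$. So the two Chern
connections differ by a $1$-form depending continuously on $x$. By the last
paragraph of \ref{angles}, the map $\alpha:F\to T^E$ is therefore homotopic
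to $\chi$. Thus $\alpha-\chi$ lifts to a function $\eta$ on $F$ with values
in the Lie algebra of $T^E$.

Let $V=J_\vartheta\nabla u$ be an invariant field of bounded length. By
$(\dagger)$ and \ref{gram}, the function $d\alpha_{e,i}(V)$ is bounded and
is $L^1$-close to the constant $\langle du_{e,i},du\rangle_{G_0}$. Its mean
is $d\chi_{e,i}(V)$, because $d\eta(V)$ has mean zero. This has two
consequences.

First, $d\chi$ has a bounded right inverse. With \ref{kernel} this gives
$$
\operatorname{dist}_{\bar h}(x,y)\leq C|\chi(x)-\chi(y)|+o(1),
$$
and so $(F,\bar h)$ has bounded diameter. Secondly, $d\eta$ is bounded and
tends to zero in $L^1$. Hence for $v\in\Prym(S)$ the functions
$\eta(\cdot+v)-\eta$ are uniformly Lipschitz and tend to zero in $L^1$,
uniformly in $v$. By (BG) they tend to zero uniformly. Therefore
$$
\alpha=\chi+\text{const}+o(1)\quad\text{on }F,
\eqno(\dagger\dagger)
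$$
and the inequality follows.
\end{proof}

\section{The limit over the regular part of the base}\label{regular}

Choose $p_t\in M_t$ over a fixed point of $U$. By Gromov's compactness
theorem we may assume that $(M_t,p_t)$ converges to a proper length space
$(X,p)$. We may also assume that the normalized volumes converge and, by
\ref{bounds}(2), that the maps $b$ converge to a continuous map $b:X\to B$.
Let $X^\circ:=b^{-1}(U)$. By \ref{gram} we may finally assume that the
$\mu_t$ converge to a map
$$
\mu:X^\circ\to Z^\circ
$$
which does not increase the lengths of paths.

\begin{proposition}\label{iso}
The map $\mu$ is an isometry for the length metrics of $X^\circ$ and
$Z^\circ$.
\end{proposition}

Since $Z^\circ$ is connected, this follows from the next two lemmas.

\begin{lemma}\label{lift}
Let $x\in X^\circ$, and let a path of length $L$ in $Z^\circ$ lead from
$\mu(x)$ to $\zeta$. Then for each $\eps>0$ there is a path of length at
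most $L+\eps$ in $X^\circ$ from $x$ to a point of $\mu^{-1}(\zeta)$.
\end{lemma}

\begin{proof}
Let $u$ be a linear function on the universal cover of $W\times T^E$, and
let $\gamma_u:[0,1]\to W\times T^E$ be its $h_Z$-gradient line starting at
a given point. The map $u\mapsto\gamma_u(1)$ is a local diffeomorphism at
$u=0$. As $u\to0$, the quotient of the length of $\gamma_u$ by the distance
of its endpoints tends to one, locally uniformly in the starting point. By
subdividing the given path, we see that it suffices to lift a path
$\gamma_u$ starting at $\mu(x)$ without increasing its length.

Let $x_t\to x$ and $\mathcal E:=|\Gamma-h_Z^{-1}|$. By \ref{fibre}, the
fibres over $W$ which meet $B(x_t,R)$ are contained in $B(x_t,R+C)$. So
\ref{gram}, \ref{mean}(2) and (BG) give
$$
\int_{B(x_t,R)\cap b^{-1}(W)}\mathcal E\ \leq\ o(1)\vol B(x_t,\eps)
$$
for fixed $R$ and $\eps$. The same holds with $\eps$ replaced by a sequence
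$\eps_t$ which tends to zero slowly enough.

The field $\nabla(u\circ\mu_t)$ is bounded, and its flow preserves the
volume because $u\circ\mu_t$ is harmonic. By Fubini's theorem there is a
flow line $y_t(\tau)$ starting in $B(x_t,\eps_t)$ with
$\int\mathcal E(y_t(\tau))\,d\tau\to0$. Here we integrate up to time one,
or up to the exit from $b^{-1}(W)$ if that comes first. The velocity of
$\mu_t\circ y_t$ is $\Gamma\,du$. By Gronwall's lemma $\mu_t\circ y_t$
converges uniformly to $\gamma_u$, and in particular there is no exit for
small $t$. The lengths of the $y_t$ tend to that of $\gamma_u$. A limit of
the $y_t$ is the required lift.
\end{proof}

\begin{lemma}\label{inj}
The map $\mu$ is injective.
\end{lemma}

\begin{proof}
Let $x_t\to x\in X^\circ$, and let $W$ be centred at $b(x)$. For small
$\eps>0$ we put
$$
\sigma:=\max(\eps-\operatorname{dist}(x_t,\cdot),0),\qquad
\rho_t:=\bar\sigma,\qquad \Omega_\eps:=b(B(x_t,\eps)).
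$$
The set $\Omega_\eps$ lies within distance $C\eps+o(1)$ of $b(x)$. We claim
that a subsequence of the $\rho_t$ converges in $L^2$ to a continuous
function which is positive at $b(x)$.

Integrate the divergence of $\sigma\xi\nabla b^j$ over $M_t$, where $\xi$
is a test function on $W$. This gives, in the sense of distributions,
$$
\textstyle\sum_k\partial_k\bigl(q\,\overline{\sigma\Gamma^{jk}}\bigr)
=q\,\overline{\langle\nabla\sigma,\nabla b^j\rangle}.
$$
By \ref{gram} the difference $\overline{\sigma\Gamma^{jk}}-\rho_tG_t^{jk}$
is $o(1)$, and it vanishes outside $\Omega_\eps$. Using $(**)$ and the
smooth convergence of $G_t$, we obtain
$$
\partial_j\rho_t=f_j+\textstyle\sum_k\partial_kf_{jk},\qquad
|f_j|\leq C,\quad |f_{jk}|\leq o(1),
$$
with functions $f_j,f_{jk}$ which vanish outside $\Omega_\eps$. By
Plancherel's theorem, the part of $\rho_t$ with frequencies larger than $R$
has $L^2$-norm at most $(C/R+o(1))|\Omega_\eps|^{1/2}$, where $|\cdot|$ is
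Lebesgue measure. Hence the functions $|\Omega_\eps|^{-1/2}\rho_t$ form a
precompact sequence in $L^2$.

On the other hand $b^{-1}(\Omega_\eps)\subseteq B(x_t,\eps+C)$ by
\ref{fibre}. So (BG) and \ref{mean}(2) give
$\int\rho_t\geq c|\Omega_\eps|$, and the $L^2$-norms of
$|\Omega_\eps|^{-1/2}\rho_t$ are bounded below. If $|\Omega_\eps|$ tended
to zero along a subsequence, these functions would tend weakly to zero,
which is impossible. Thus $|\Omega_\eps|$ is bounded below, and a
subsequence of the $\rho_t$ converges in $L^2$. The limit $\rho$ has
bounded gradient and so is continuous.

Let $\eps'<\eps/2$. By the last assertion of \ref{fibre} we have
$\rho_t\geq c$ on $\Omega_{\eps'}$, where $c$ depends on $\eps$ but not on
$\eps'$. Since $|\Omega_{\eps'}|$ is bounded below, $\rho$ takes a value
$\geq c$ within distance $C\eps'$ of $b(x)$. Letting $\eps'\to0$ proves the
claim.

Now let $\mu(x)=\mu(y)$ and $y_t\to y$. We apply the claim to both points.
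Along a subsequence, the two functions $\rho_t$ are both positive at some
point of $W$. So one fibre meets both $B(x_t,\eps)$ and $B(y_t,\eps)$, at
points where the values of $\alpha$ differ by at most $C\eps+o(1)$. By
\ref{fibre} we get $\operatorname{dist}(x,y)\leq C\eps$, with $C$
independent of $\eps$. Hence $x=y$.
\end{proof}

\section{Proof of theorem \ref{main}}\label{end}

\begin{lemma}\label{dense}
The subset $X^\circ$ is dense in $X$ and has full measure. Its length
metric is the restriction of the metric of $X$.
\end{lemma}

\begin{proof}
Fix $R$. By \ref{bounds}(2) there is a constant $C$ such that
$v:=\log(C/|P\circ b|)\geq1$ on $B(p_t,4R)$. The function $v$ is
superharmonic, since $P\circ b$ is holomorphic. Testing with $\xi^2/v$
gives
$$
\int\xi^2|\nabla\log v|^2\leq4\int|\nabla\xi|^2
$$
for every cutoff function $\xi$ on this ball. (One applies this to
$\min(v,j)$ and lets $j\to\infty$.) By (BG) the mean of $|\nabla\log v|$
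over $B(p_t,2R)$ is bounded.

Let $x\in X^\circ$ and $y\in X$ lie in $B(p,R)$, and choose $x_t\to x$ and
$y_t\to y$. For small $\eps$ the function $v$ is bounded on $B(x_t,\eps)$.
By (CC) and (BG) there is a minimal geodesic from $B(x_t,\eps)$ to
$B(y_t,\eps)$ along which the integral of $|\nabla\log v|$ is bounded
independently of $t$. On these geodesics $|P\circ b|$ is therefore bounded
below. In the limit we get a path in $X^\circ$ of length at most
$\operatorname{dist}(x,y)+2\eps$, whose endpoints are within $\eps$ of $x$
and $y$. Since $X^\circ$ is open and contains $p$, this proves the density
and the last assertion.

In the same way (CC) shows that the mean of $\log v$ over $B(p_t,R)$ is
bounded. So the relative volume of $\{|P\circ b|<\eps\}$ in this ball tends
to zero with $\eps$, uniformly in $t$. Hence $X^\circ$ has full measure.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
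By \ref{iso} and \ref{dense}, the space $X$ is the metric completion of
$Z^\circ$. The preimage of $Z^\circ$ in
$B'_\reg\times(T\times\mathfrak t_\C)^E$ is the complement of an analytic
set of real codimension at least two, whose removal does not change
distances. Thus
$$
X=\hat B\times\prod_{e\in E}(Y,w_eh_Y),
$$
where $\hat B$ is the completion of $(B'_\reg,G')$. The map $b:X\to B$
induces a continuous map $\hat B\to B'$ which is the identity on $B'_\reg$.

We construct its inverse. The roots of a polynomial of degree $n$ are
$1/n$-H\"older in its coefficients, and on the cylindrical ends of
$\tilde C_0\setminus D$ the elements of $B'$ decay like $e^{-2\pi s}$. So
the plurisubharmonic function $K'$ is locally $1/n$-H\"older. Let
$m':=\dim_\C B'$. Testing with a cutoff function shows that $\Delta K'$ has
mass at most $C\eps^{2m'-2+1/n}$ on Euclidean balls of radius $\eps$ in a
bounded region. Let $f$ be a bounded $1$-Lipschitz function on
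$(B'_\reg,G')$. Its Euclidean gradient satisfies
$|\nabla f|^2\leq C\Delta K'$. Since $B'\setminus B'_\reg$ has real
codimension at least two, $f$ lies in $W^{1,2}_{\rm loc}(B')$. By Morrey's
lemma $f$ is locally $1/2n$-H\"older, with a constant independent of $f$.
Applying this to truncated distance functions, we see that the identity of
$B'_\reg$ extends to a continuous map $B'\to\hat B$. The two maps are
inverse to each other, because they are so on a dense set. This proves (1).
It also shows that $X=Z$, and that $b:X\to B$ is the map described in (3).

In particular $b:X\to B$ is proper. Let $Q\subset B$ be a closed ball
containing $0$ and $b(p)$, and choose $R$ with
$b^{-1}(Q)\subset B(p,R)$. The preimage of $Q$ in $M_t$ is connected and
contains $p_t$. For small $t$ it contains no point at distance $R+1$ from
$p_t$, since a limit of such points would contradict the choice of $R$. So
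it is contained in $B(p_t,R+1)$. As $b(o_t)=0$, a subsequence of the $o_t$
converges to a point of $b^{-1}(0)\subset Z$. This proves (3) and the first
assertion of (2).

Finally, $\chi$ is surjective by the proof of \ref{fibre}. So by
$(\dagger\dagger)$ the image under $\alpha$ of the Haar measure of a fibre
tends to the Haar measure of $T^E$. By \ref{mean}(2) and \ref{base}, the
limit measure on $Z^\circ$ is therefore a multiple of the volume of $h_Z$.
By \ref{dense} there is no mass outside $Z^\circ$.
\end{proof}

\begin{thebibliography}{MSWW}

\bibitem[AB]{AB} M. F. Atiyah, R. Bott, The Yang--Mills equations over
Riemann surfaces. Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan, S. Ramanan, Spectral
curves and the generalised theta divisor. J. Reine Angew. Math. 398 (1989).

\bibitem[CC1]{CC1} J. Cheeger, T. H. Colding, Lower bounds on Ricci
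curvature and the almost rigidity of warped products. Ann. of Math. 144
(1996).

\bibitem[CC2]{CC2} J. Cheeger, T. H. Colding, On the structure of spaces
with Ricci curvature bounded below II. J. Differential Geom. 54 (2000).

\bibitem[CY]{CY} S. Y. Cheng, S. T. Yau, Differential equations on
Riemannian manifolds and their geometric applications. Comm. Pure Appl.
Math. 28 (1975).

\bibitem[DN]{DN} D. Dumas, A. Neitzke, Asymptotics of Hitchin's metric on
the Hitchin section. Comm. Math. Phys. 367 (2019).

\bibitem[Fr]{Fr} L. Fredrickson, Exponential decay for the asymptotic
geometry of the Hitchin metric. Comm. Math. Phys. 375 (2020).

\bibitem[FY]{FY} L. Fredrickson, A. Yae, Hyperk\"ahler degenerations from
parabolic $\mathrm{SL}(2,\C)$-Higgs bundles moduli spaces on the punctured
sphere to hyperpolygon spaces. arXiv:2601.10656.

\bibitem[GW]{GW} M. Gross, P. M. H. Wilson, Large complex structure limits
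of K3 surfaces. J. Differential Geom. 55 (2000).

\bibitem[HHM]{HHM} L. Heller, S. Heller, C. Meneses, Semiclassical limits
of strongly parabolic Higgs bundles and hyperpolygon spaces.
arXiv:2512.24236.

\bibitem[H1]{H1} N. J. Hitchin, The self-duality equations on a Riemann
surface. Proc. London Math. Soc. 55 (1987).

\bibitem[H2]{H2} N. J. Hitchin, Stable bundles and integrable systems. Duke
Math. J. 54 (1987).

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, Homological mirror symmetry
and torus fibrations. In: Symplectic geometry and mirror symmetry, World
Scientific (2001).

\bibitem[Li]{Li} Y. Li, On collapsing Calabi--Yau fibrations.
J. Differential Geom. 117 (2021).

\bibitem[MSWW]{MSWW} R. Mazzeo, J. Swoboda, H. Weiss, F. Witt, Asymptotic
geometry of the Hitchin metric. Comm. Math. Phys. 367 (2019).

\bibitem[Mo]{Mo} T. Mochizuki, Asymptotic behaviour of certain families of
harmonic bundles on Riemann surfaces. J. Topol. 9 (2016).

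\bibitem[Ni]{Ni} N. Nitsure, Moduli space of semistable pairs on a curve.
Proc. London Math. Soc. 62 (1991).

\bibitem[Od]{Od} Y. Odaka, Tropical geometric compactification of moduli,
II: $A_g$ case and holomorphic limits. arXiv:1705.05545.

\bibitem[Si]{Si} C. T. Simpson, Higgs bundles and local systems. Publ.
Math. IHES 75 (1992).

\bibitem[Sw1]{Sw1} J. Swoboda, Moduli spaces of Higgs bundles on
degenerating Riemann surfaces. Adv. Math. 322 (2017), arXiv:1507.04382.

\bibitem[Sw2]{Sw2} J. Swoboda, The Hitchin fibration under degenerations to
noded Riemann surfaces. arXiv:1609.04928.

\bibitem[TZ]{TZ} V. Tosatti, Y. Zhang, Collapsing hyperk\"ahler manifolds.
Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\end{thebibliography}

\end{document}
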